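# Differential equations driven by symmetric Markov processes under the Lipschitz condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a symmetric Markov process and $u$ a vector of functions locally in the domain of its Dirichlet form. We solve Fisk–Stratonovich equations driven by $u(X)$, assuming only that the vector fields are Lipschitz. The Wong–Zakai approximations converge to a flow of homeomorphisms with derivatives in every $L^p_{\rm loc}$. The flow depends continuously on the data and is defined under the law for quasi-everywhere starting point. The result appears to be new even for Brownian motion. As an application, degenerate Brownian Stratonovich equations with $C^{1,\varepsilon}$ coefficients have pathwise unique solutions. The method also covers divergence-free vector fields in $H^1$.

## 1. Introduction

This paper is concerned with the Fisk–Stratonovich equation

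$$dY_t=V_0(Y_t)\,dt+\sum_{i=1}^kV_i(Y_t)\circ dA^i_t,\qquad Y_0=y\in\mathbb R^n,\tag{1.1}$$

driven by the Dirichlet process $A_t=u(X_t)-u(X_0)$. Here $X$ is the symmetric Markov process of an arbitrary regular Dirichlet form, possibly with jumps and killing, and the components of $u$ are locally in the domain of the form. In general $A$ is not a semimartingale. We show that (1.1) can be solved under the condition that Itô imposed on his equations: the vector fields need only be Lipschitz.

Integration against $A$ goes back to Nakao [24] and to Lyons and Zheng [21]. Chen, Fitzsimmons, Kuwae and Zhang [3] developed it for general symmetric processes. Kuwae [16] constructed Itô and Fisk–Stratonovich integrals under the law for quasi-everywhere starting point and proved the corresponding Itô formulas. In these works the integrand is a function of $X$. They do not reach (1.1), whose integrand depends on the whole past.

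Equation (1.1) has so far been treated by Lyons' theory of rough paths [20]. Bass, Hambly and Lyons [1] did this for reversible processes satisfying a Hölder-type condition. Lejay [19] and Friz and Victoir [12] did it for divergence form operators. See [4] for jumps and [2] for reversible random walks. This approach needs at least two derivatives of the vector fields. Davie's examples [7] show that a deterministic theory cannot do with fewer for signals as rough as Brownian motion.

A second derivative is also the usual requirement for Brownian motion itself. The Itô form of (1.1) contains the drift $\frac12\sum_i\partial_{V_i}V_i$, which is only bounded and measurable when the $V_i$ are Lipschitz. The Wong–Zakai theorem [31] and its extensions assume more regularity, and the Sobolev theory of [11] differentiates the Itô drift. Fewer derivatives are known to suffice when the fields commute [10, 29] or the noise is elliptic [30, 22]. Without these assumptions, Le Bris and Lions [17] solved the Fokker–Planck equation for Sobolev fields, and Le Jan and Raimond [18] constructed flows of kernels in a symmetric setting.

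We prove that, for Lipschitz fields, the Wong–Zakai approximations of (1.1) converge to a flow of homeomorphisms of $\mathbb R^n$ (Theorem 4.1). No ellipticity or commutativity is assumed, and there is no condition on the jumps or the energy measure of $u$. The flow is the unique continuous extension of the classical solution map, and it satisfies (1.1) as an integral equation (Theorem 4.2). For $C^{1,\varepsilon}$ fields, it is the only solution of the associated rough equation when $A$ has a suitable lift (Theorem 5.1). In the Brownian case it is then also the only solution of the Itô equation (Theorem 5.2). Finally, we obtain a DiPerna–Lions theorem for divergence-free fields in $H^1$ (Theorem 5.3).

One derivative suffices for the following reason. The logarithm of the derivative of the flow is a Stratonovich integral along the induced motion on the tangent bundle. Its integrand is bounded by the Lipschitz constant. The induced motion is reversible up to a Jacobian, which is an integral of the same kind. All these integrals can therefore be estimated by forward and backward martingales, without differentiating the integrand.

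The forward–backward decomposition is due to Lyons and Zheng [21]; a discrete version is used in [25]. Shaposhnikov [28] used time reversal to treat bounded drifts with additive noise, and deduced uniqueness from the Hölder continuity of a flow. We borrow the latter argument. The logarithmic functional used for Sobolev fields is that of Crippa and De Lellis [6].

Section 2 fixes the setting and recalls the semimartingale case. Section 3 proves the basic estimate for reversible chains. Section 4 constructs the flow. Section 5 treats uniqueness and Sobolev fields, and ends with examples.

## 2. Preliminary facts

Let $E$ be a locally compact separable metric space and $m$ a Radon measure with full support. Let $(\mathcal E,\mathcal F)$ be a regular Dirichlet form on $L^2(E;m)$, with Hunt process $(X_t,\theta_t,\zeta,\mathbb P_x)$, transition function $P_t$ and resolvent $R_\alpha$. We follow the terminology of [14] and always take quasi-continuous Borel versions.

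As in [16], $\dot{\mathcal F}_{\rm loc}$ consists of the functions $u$ for which there are $u_l\in\mathcal F$ and increasing finely open sets $O_l$ such that $u=u_l$ on $O_l$ and the exit times $\tau_{O_l}$ tend to $\zeta$, $\mathbb P_x$-a.s. for q.e. $x$. For $u=(u^1,\dots,u^k)$ we write $A_t=u(X_t)-u(X_0)$ and $\mathcal E(u)=\sum_i\mathcal E(u^i,u^i)$.

If $u\in\mathcal F^k$, then

$$\iint|u(x')-u(x)|^2P_h(x,dx')\,m(dx)\le2h\,\mathcal E(u).\tag{2.1}$$

By Fatou's lemma, this gives

$$\mathbb E_m\sum_{s<T\wedge\zeta}|\Delta A_s|^2\le2T\mathcal E(u).\tag{2.2}$$

On $\{T<\zeta\}$, the measure $\mathbb P_m$ is invariant under reversal of the path on $[0,T]$; see [3].

For compact $K\subset E$, put $\Omega_{K,T}=\{X_s\in K\text{ for all }s\le T\}$. This set has finite $\mathbb P_m$-measure. Processes on $[0,\zeta[$ converge *u.c.p.* if they converge uniformly on $[0,T]$ in $\mathbb P_m$-measure on $\Omega_{K,T'}$, for all $K$ and $T<T'$. Equivalently, they converge uniformly on $[0,T]$ in $\mathbb P_\nu$-probability on $\{T<\zeta\}$, for every $T$ and every probability $\nu\ll m$. For a process defined on a grid, uniformity refers to the grid points.

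For vector fields $V=(V_0,\dots,V_k)$ on $\mathbb R^n$, set

$$\|V\|=\max_i\big(|V_i(0)|+\operatorname{Lip}V_i\big),\qquad z\cdot V=\sum_{i=1}^kz^iV_i\quad(z\in\mathbb R^k).$$

We write $V^r\to V$ if the convergence is locally uniform and $\sup_r\|V^r\|<\infty$. The time-one map of a vector field $W$ is $\exp(W)$, and composition of maps is denoted by juxtaposition.

Let $D_R$ be the centered ball of radius $R$. Let $\mathcal H$ be the group of homeomorphisms $\Phi$ of $\mathbb R^n$ such that $\Phi$ and $\Phi^{-1}$ belong to $C^\alpha(D_R)$ for all $\alpha<1$ and all $R$. Convergence of both maps in all these spaces makes $\mathcal H$ a topological group with a complete metric $\varrho$. Put

$$|\Phi|_l=\|\Phi\|_{W^{1,n+l}(D_l)}+\|\Phi^{-1}\|_{W^{1,n+l}(D_l)},\qquad l\ge1.$$

By Morrey's inequality and the Arzelà–Ascoli theorem, every set

$$\mathcal C=\{\Phi:|\Phi|_l\le c_l\text{ for all }l\}\tag{2.3}$$

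is compact in $\mathcal H$. Hence $\varrho$ is uniformly equivalent on $\mathcal C$ to pointwise convergence on $\mathbb Q^n$.

**Definition 2.1** (Wong–Zakai approximation). For $0<h\le1$, let $j_h=\lceil h^{-1/2}\rceil$. Set $\tau_j=j_hh$ if $j_h$ divides $j$, and $\tau_j=0$ otherwise. Define $\Phi^h_0={\rm id}$ and

$$\Phi^h_{jh}=\exp(\tau_jV_0)\,\exp\big((A_{jh}-A_{(j-1)h})\cdot V\big)\,\Phi^h_{(j-1)h},\qquad jh<\zeta.\tag{2.4}$$

When $V_0=0$, this is exactly the solution of (1.1), at the grid points, with $A$ replaced by its polygonal interpolation. In general the drift is applied on a coarser grid, at most $Th^{-1/2}$ times up to time $T$.

Suppose now that all $V_i$ belong to $C_b^\infty$, and put $e(y,z)=\exp(z\cdot V)(y)$. For a semimartingale $Z$, the canonical (Marcus) equation is

$$\begin{aligned}Y_t=y&+\int_0^tV_0(Y_s)\,ds+\int_0^t\partial_ze(Y_{s-},0)\,dZ_s+\frac12\int_0^t\partial_z^2e(Y_{s-},0)\,d[Z]^c_s\\&+\sum_{s\le t}\big\{e(Y_{s-},\Delta Z_s)-Y_{s-}-\partial_ze(Y_{s-},0)\Delta Z_s\big\}.\end{aligned}\tag{2.5}$$

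It has a unique solution, and the solutions form a right-continuous, left-limited (rcll) flow of diffeomorphisms [15, Section 3]. The next lemma is classical in substance.

**Lemma 2.1.** *Suppose that $V_i\in C_b^\infty$, and that $Z$ has bounded jumps and no jump at any fixed time. Define $\Phi^h$ by (2.4) with $Z$ in place of $A$. Then $\max_{jh\le T}|\Phi^h_{jh}(y)-Y_{jh}|\to0$ in probability.*

*Proof.* By stopping, we may assume that $Z$ is bounded. For $jh\le t<(j+1)h$, put $Y^h_t=e(\Phi^h_{jh}(y),Z_t-Z_{jh})$. For $jh<s\le(j+1)h$, put $\eta^h_s=Z_{s-}-Z_{jh}$. Then $\eta^h_s\to0$ boundedly for every $s$. Let $\tau^h_t=\sum_{jh\le t}\tau_j$.

Apply Itô's formula on each grid interval. The function $e(y,z)-y$ has bounded derivatives for bounded $z$. Hence $Y^h$ satisfies (2.5), with the first integral replaced by $\int V_0(Y^h_{s-})\,d\tau^h_s$, up to two errors. The first is an integral against $Z$ with integrand $O(|\eta^h|)$. The second has total variation at most $C\int|\eta^h|\,d\operatorname{tr}[Z]+Cj_hh$. Both tend to zero uniformly in probability, by dominated convergence for stochastic integrals.

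Also $\int V_0(Y_{s-})\,d\tau^h_s\to\int V_0(Y_s)\,ds$ uniformly. In the equation for $Y^h-Y$, the remaining coefficients are Lipschitz, the constant of the jump term being $C|\Delta Z_s|^2$. The Gronwall lemma for semimartingale equations [23, Lemma 29.1] completes the proof. ∎

We call $(V,u)$ a *classical pair* if $V_i\in C_b^\infty$ and $u^i=R_1f^i$ with bounded Borel $f^i\in L^2(E;m)$. Then $A$ is a bounded, quasi-left-continuous semimartingale under every $\mathbb P_x$, so Lemma 2.1 applies. If $\|V\|<\infty$ and $u\in\mathcal F^k$, there are classical pairs with $V^r\to V$ and $\mathcal E(u^r-u)\to0$.

## 3. Flows over reversible chains

Let $\pi(x,dx')$ be an $m$-symmetric Markov kernel on $E$. Let $x_0,\dots,x_N$ be the associated chain, with laws $\mathbf P_x$ and $\mathbf P=\int\mathbf P_x\,m(dx)$. Fix an antisymmetric function $z:E\times E\to\mathbb R^k$, and put

$$z_j=z(x_{j-1},x_j),\qquad q(x)=\int|z(x,x')|^2\pi(x,dx').$$

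We assume that $q<\infty$ $m$-a.e.

Let $W$ be a manifold, with a probability measure $\mu$ having a positive continuous density. Let $F_z$, $z\in\mathbb R^k$, be a measurable family of diffeomorphisms of $W$ with $F_{-z}=F_z^{-1}$. Let $G_1,\dots,G_N$ be diffeomorphisms, equal to the identity unless $j$ belongs to a given set $I$. Starting from $w_0=w$, define

$$w_j'=F_{z_j}w_{j-1},\qquad w_j=G_jw_j'.$$

Let $J(w)$ be the Jacobian of $w\mapsto w_N$ with respect to $\mu$, so that $\int f(w_N)J\,d\mu=\int f\,d\mu$.

We call a measurable function $\xi(z,w)$ *odd* if $\xi(-z,F_zw)=-\xi(z,w)$. For an odd $\xi$ with $|\xi(z,w)|\le{\rm const}\,|z|$, put

$$\xi_j=\xi(z_j,w_{j-1}),\qquad S^*=\max_{j\le N}|\xi_1+\dots+\xi_j|,\qquad\psi(x,w)=\int\xi(z(x,x'),w)^2\pi(x,dx'),$$

$$Q=\sum_{j=1}^N\big\{\xi_j^2+\psi(x_{j-1},w_{j-1})+\psi(x_j,w_j')\big\}+\sum_{j\in I}\big\{\psi(x_j,w_j)^{1/2}+\psi(x_j,w_j')^{1/2}\big\}.$$

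No continuity of $\xi$ enters the following estimate.

**Lemma 3.1.** *For $\lambda\ge1$ and Borel $K\subset E$,*

$$\mathbf E\Big[\mathbf 1_K(x_0)\mathbf 1_K(x_N)\int_WJ^{1/2}e^{\lambda S^*-13\lambda^2Q}\,d\mu\Big]\le4e^\lambda m(K).$$

*Proof.* Put $b(x,w)=\int\xi(z(x,x'),w)\,\pi(x,dx')$, so that $b^2\le\psi$. Define

$$d_j=\xi(z_j,w_{j-1})-b(x_{j-1},w_{j-1}),\qquad\hat d_j=\xi(-z_j,w_j')-b(x_j,w_j').$$

Since $\xi$ is odd,

$$2\xi_j=d_j-\hat d_j+b(x_{j-1},w_{j-1})-b(x_j,w_j').$$

On summation the terms containing $b$ cancel, except at the two ends and at the indices in $I$. What remains of them is at most $1+Q$ in absolute value. Therefore

$$S^*\le M^*+\hat M^*+1+Q,\qquad M^*=\max_j\Big|\sum_{i\le j}d_i\Big|,\quad\hat M^*=\max_j\Big|\sum_{i>j}\hat d_i\Big|.\tag{3.1}$$

For fixed $w$, the $d_j$ are martingale differences under $\mathbf P_x$. Let $v_j$ be their conditional variances. Then $\sum(d_j^2+v_j)\le3Q$. The inequality $e^{t-t^2/2}\le1+t+t^2/2$, valid for all real $t$, shows that

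$$L_j=\exp\Big(\theta\sum_{i\le j}d_i-\frac{\theta^2}2\sum_{i\le j}(d_i^2+v_i)\Big)$$

is a supermartingale (cf. [8]). By the maximal inequality, $\mathbf E_x\max_jL_j^{1/2}\le2$. Taking $\theta=\pm4\lambda$, we obtain

$$\mathbf E\Big[\mathbf 1_K(x_0)\int e^{2\lambda M^*-12\lambda^2Q}\,d\mu\Big]\le4m(K).\tag{3.2}$$

Next fix $w_N$ instead of $w_0$. The reversed chain $x_N,\dots,x_0$ has the same $\mathbf P$-law as the original one. Moreover,

$$w_j'=G_j^{-1}w_j,\qquad w_{j-1}=F_{-z_j}w_j',\qquad-z_j=z(x_j,x_{j-1}).$$

Thus $w_j'$ is determined by $w_N$ and $x_N,\dots,x_j$. It follows that $\hat d_N,\dots,\hat d_1$ are martingale differences for the reversed chain, and the preceding argument applies to them. Changing variables from $w_N$ back to $w_0$ gives

$$\mathbf E\Big[\mathbf 1_K(x_N)\int Je^{2\lambda\hat M^*-12\lambda^2Q}\,d\mu\Big]\le4m(K).\tag{3.3}$$

By (3.1),

$$J^{1/2}e^{\lambda S^*-13\lambda^2Q}\le e^\lambda\cdot e^{\lambda M^*-6\lambda^2Q}\cdot J^{1/2}e^{\lambda\hat M^*-6\lambda^2Q}.$$

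Now apply the Schwarz inequality, (3.2) and (3.3). ∎

Let $\tau_j\ge0$ vanish outside $I$ and satisfy $\sum\tau_j\le T$. Define $\Phi_0={\rm id}$ and $\Phi_j=\exp(\tau_jV_0)\exp(z_j\cdot V)\Phi_{j-1}$, and put

$$U=\sum_{j=1}^N|z_j|^2+\sum_{j=0}^Nq(x_j)+\sum_{j\in I}q(x_j)^{1/2}.$$

**Proposition 3.1.** *There is a constant $C=C(n,k,l,T,\Lambda)$ such that, whenever $\|V\|\le\Lambda$,*

$$\mathbf E\Big[\mathbf 1_K(x_0)\mathbf 1_K(x_N)\,e^{-CU}\max_{j\le N}|\Phi_j|_l^{\,n+l}\Big]\le C\,m(K).$$

*Proof.* By mollification, lower semicontinuity of the norms and Fatou's lemma, we may assume that $V$ is smooth. Write $\langle y\rangle=(1+|y|^2)^{1/2}$. Take $W=\mathbb R^n\times\mathbb R^n$ and

$$\mu(dy\,dv)=c\,\langle y\rangle^{-n-1}\langle v\rangle^{-n-1}\,dy\,dv.$$

A diffeomorphism $f$ of $\mathbb R^n$ acts on $W$ by $(y,v)\mapsto(f(y),\nabla f(y)v)$. Let $F_z$ and $G_j$ be the actions of $f_z=\exp(z\cdot V)$ and $\exp(\tau_jV_0)$. Then $w_j=(y_j,v_j)=(\Phi_j(y),\nabla\Phi_j(y)v)$.

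The three functions

$$\log\frac{\langle f_z(y)\rangle}{\langle y\rangle},\qquad\log\frac{\langle\nabla f_z(y)v\rangle}{\langle v\rangle},\qquad\log\det\nabla f_z(y)$$

are odd. Differentiation along the flow of $z\cdot V$ shows that each is bounded by $C|z|$, where $C$ involves only $\Lambda$ and the dimensions. So $Q\le CU$ for each of them. Let $S_1^*,S_2^*,S_3^*$ be the corresponding maxima, and let $\Sigma=\Sigma(y,v)$ be their sum.

The drift step changes each of the three logarithms by at most $C\tau_j$. Hence, for all $j$,

$$\Big|\log\frac{\langle y_j\rangle}{\langle y\rangle}\Big|,\quad\Big|\log\frac{\langle v_j\rangle}{\langle v\rangle}\Big|,\quad\big|\log\det\nabla\Phi_j(y)\big|\ \le\ \Sigma+C.\tag{3.4}$$

Since

$$J=(\det\nabla\Phi_N(y))^2\Big(\frac{\langle y\rangle\langle v\rangle}{\langle y_N\rangle\langle v_N\rangle}\Big)^{n+1},$$

we have $J^{-1/2}\le Ce^{(n+2)\Sigma}$. Consequently $e^{\lambda\Sigma}\le CJ^{1/2}\sum_ie^{3(\lambda+n+2)S_i^*}$. Lemma 3.1 gives, for each $\lambda\ge1$,

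$$\mathbf E\Big[\mathbf 1_K(x_0)\mathbf 1_K(x_N)\,e^{-C_\lambda U}\int e^{\lambda\Sigma}\,d\mu\Big]\le C_\lambda m(K).$$

It remains to show that $\max_j|\Phi_j|_l^p\le C\int e^{\lambda\Sigma}d\mu$, where $p=n+l$ and $\lambda$ depends only on $n$ and $l$. For any matrix $\Gamma$ and $a\ge0$, we have $|\Gamma|^a\le C_a\int_{|v|\le1}|\Gamma v|^a\,dv$. By (3.4), $|\nabla\Phi_j(y)v|\le Ce^{\Sigma(y,v)}$ for $|v|\le1$, and $|\Phi_j(y)|\le Ce^{\Sigma(y,v)}$ on $D_l$. This bounds the norm of $\Phi_j$.

For the inverse, write $\Gamma=\nabla\Phi_j(y)$. Then

$$\|\Phi_j^{-1}\|^p_{W^{1,p}(D_l)}\le C\int_{\{|y_j|<l\}}\big(|y|^p+|\Gamma^{-1}|^p\big)\det\Gamma\,dy.$$

On the domain of integration, (3.4) gives $\langle y\rangle\le Ce^{\Sigma(y,v)}$ and $(\det\Gamma)^{\pm1}\le Ce^{\Sigma(y,v)}$ for every $v$. Also $|\Gamma^{-1}|\le|\Gamma|^{n-1}/\det\Gamma$. So the integrand is at most $C\langle y\rangle^{-n-1}\int_{|v|\le1}e^{\lambda\Sigma}dv$, with $\lambda=np+n+2$. ∎

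## 4. Equations driven by Dirichlet processes

We first obtain two estimates for (2.4) that are uniform in the mesh. In this section $N=\lfloor T/h\rfloor$.

**Lemma 4.1.** *Given $K$, $T$, $\Lambda$ and $\varepsilon>0$, there is a compact set $\mathcal C$ of the form (2.3) such that*

$$\mathbb P_m\big(\Omega_{K,T}\cap\{\Phi^h_{jh}\notin\mathcal C\text{ for some }j\le N\}\big)\le\varepsilon$$

*whenever $h\le1$, $\|V\|\le\Lambda$, $u\in\mathcal F^k$ and $\mathcal E(u)\le\Lambda$.*

*Proof.* Apply Proposition 3.1 with

$$\pi(x,dx')=P_h(x,dx')+(1-P_h1(x))\,\delta_x(dx'),\qquad z(x,x')=u(x')-u(x).\tag{4.1}$$

The $\mathbb P_m$-law of $(X_0,X_h,\dots,X_{Nh})$ on $\{Nh<\zeta\}$ is dominated by $\mathbf P$. By (2.1), $\int q\,dm\le2h\Lambda$. The set $I=\{j\le N:\tau_j>0\}$ has at most $Th^{-1/2}$ elements. Stationarity and the Schwarz inequality give

$$\mathbf E[\mathbf 1_K(x_0)U]\le(2N+1)\,2h\Lambda+Th^{-1/2}\big(2h\Lambda\,m(K)\big)^{1/2},$$

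which is bounded uniformly in $h$. Hence, for all $a,c>0$,

$$\mathbb P_m\big(\Omega_{K,T}\cap\{\max_j|\Phi^h_{jh}|_l>c\}\big)\le C/a+Ce^{Ca}c^{-n-l}.$$

Choose $a$ and then $c=c_l$ to make this at most $2^{-l}\varepsilon$. ∎

**Lemma 4.2.** *Let $u,u^r\in\mathcal F^k$, $\mathcal E(u^r-u)\to0$ and $V^r\to V$. Let $\Phi^{r,h}$ be the approximation (2.4) for $(V^r,u^r)$. Then, for every $\varepsilon>0$,*

$$\lim_{r\to\infty}\sup_{h\le1}\mathbb P_m\Big(\Omega_{K,T}\cap\Big\{\max_{j\le N}\varrho(\Phi^{r,h}_{jh},\Phi^h_{jh})>\varepsilon\Big\}\Big)=0.$$

*Proof.* By Lemma 4.1 and the remark following (2.3), it suffices to compare the two orbits of a fixed point $y$. Lemma 4.1 bounds these orbits in measure, and (2.1) bounds the largest increments of the drivers. So, outside a set of arbitrarily small measure, the orbits and the integral curves joining their points stay in a ball $D_R$ independent of $r$ and $h$. Composing the fields with the nearest point projection onto $\overline D_R$, we may assume that they are uniformly bounded and converge uniformly.

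Let

$$\delta=\max_i\|V_i^r-V_i\|_\infty+\mathcal E(u^r-u)^{1/2}+1/r,\qquad\chi(\theta)=|\theta|\wedge\delta.$$

On $\mathbb R^{n+1}\ni(y,\theta)$, consider the fields

$$\bar V_i=\big(V_i+\delta^{-1}\chi(\theta)(V_i^r-V_i),\,0\big)\quad(0\le i\le k),\qquad\bar V_{k+i}=\big(\chi(\theta)V_i^r,\,0\big)\quad(1\le i\le k),$$

with driver $\bar u=(u,\delta^{-1}(u^r-u))$. Both $\|\bar V\|$ and $\mathcal E(\bar u)$ are bounded uniformly in $r$. The approximation (2.4) for this system leaves $\theta$ fixed. It equals $\Phi^h$ at $\theta=0$ and $\Phi^{r,h}$ at $\theta=\delta$.

By Lemma 4.1 in dimension $n+1$, its local $C^{1/2}$ norm is bounded in measure, uniformly in $r$ and $h$. Thus $\max_j|\Phi^{r,h}_{jh}(y)-\Phi^h_{jh}(y)|\le C\delta^{1/2}$ outside a set of arbitrarily small measure. ∎

We can now state the main result.

**Theorem 4.1** (Flows for Lipschitz vector fields). *Let $u\in(\dot{\mathcal F}_{\rm loc})^k$, and let $V_0,\dots,V_k$ be Lipschitz vector fields on $\mathbb R^n$. There is an adapted rcll process $\Phi=\Phi(V,u)$ on $[0,\zeta[$, with values in $\mathcal H$, that has the following properties.*

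1. *The approximations $\Phi^h$ converge to $\Phi$ u.c.p. in $\mathcal H$ as $h\to0$. In particular, $\Phi$ is unique up to $\mathbb P_m$-null sets.*
2. *$\mathbb P_m$-a.e., $\Phi_t$ and $\Phi_t^{-1}$ belong to $W^{1,p}_{\rm loc}$ for all $p<\infty$, with norms locally bounded in $t<\zeta$.*
3. *If $V^r\to V$, $u^r-u\in\mathcal F^k$ and $\mathcal E(u^r-u)\to0$, then $\Phi(V^r,u^r)\to\Phi(V,u)$ u.c.p. For a classical pair, $\Phi$ is the flow of (2.5).*
4. *There are classical pairs whose flows converge to $\Phi$ locally uniformly on $[0,\zeta[$, $\mathbb P_m$-a.e. Every such sequence of flows converges $\mathbb P_x$-a.s. for q.e. $x$. For q.e. $x$, the limit is independent of the sequence and satisfies $\Phi_{s+t}=(\Phi_t\circ\theta_s)\,\Phi_s$ on $\{s+t<\zeta\}$, $\mathbb P_x$-a.s.*

*Proof.* *Step 1.* Let $(V,u)$ be classical, and let $\Phi$ be the flow of (2.5). By Lemma 2.1, along a subsequence of dyadic meshes we have $\Phi^h_t(y)\to\Phi_t(y)$ for all dyadic $t$ and rational $y$, almost everywhere. Take $\mathcal C$ from Lemma 4.1. Fatou's lemma, the compactness of $\mathcal C$ and right-continuity give

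$$\mathbb P_m\big(\Omega_{K,T}\cap\{\Phi_t\notin\mathcal C\text{ for some }t<T\}\big)\le\varepsilon.\tag{4.2}$$

Both $\Phi^h$ and $\Phi$ therefore lie in $\mathcal C$ outside a small set. So the pointwise convergence in Lemma 2.1 implies (1).

*Step 2.* Let $u\in\mathcal F^k$. Choose classical pairs $(V^r,u^r)$ converging to $(V,u)$, with flows $\Phi^r$. By right-continuity, $\sup_{t<T}\varrho(\Phi^r_t,\Phi^{r'}_t)$ is the increasing limit of the maxima over dyadic grids. Step 1 then gives

$$\mathbb P_m\Big(\Omega_{K,T}\cap\Big\{\sup_{t<T}\varrho(\Phi^r_t,\Phi^{r'}_t)>3\varepsilon\Big\}\Big)\le\sup_h\mathbb P_m\Big(\Omega_{K,T}\cap\Big\{\max_j\varrho(\Phi^{r,h}_{jh},\Phi^{r',h}_{jh})>\varepsilon\Big\}\Big).\tag{4.3}$$

By Lemma 4.2, $\Phi^r$ is Cauchy u.c.p. Its limit $\Phi$ is adapted and rcll. At grid points,

$$\varrho(\Phi^h,\Phi)\le\varrho(\Phi^h,\Phi^{r,h})+\varrho(\Phi^{r,h},\Phi^r)+\varrho(\Phi^r,\Phi).$$

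Letting $h\to0$ and then $r\to\infty$ proves (1). With (1) established, the proofs of (4.2) and (4.3) apply to all pairs with $u\in\mathcal F^k$. They yield (2) and (3).

*Step 3.* Let $u=u_l$ on $O_l$, as in the definition of $\dot{\mathcal F}_{\rm loc}$. The approximations for $u$ and $u_l$ coincide before $\tau_{O_l}$. By (1), the processes $\Phi(V,u_l)$ are therefore consistent on these intervals. They define $\Phi$ on $[0,\zeta[$, and (1)–(3) carry over.

*Step 4.* A diagonal argument and passage to a subsequence give a sequence $\Phi^r$ as in (4). Classical flows can be defined under all $\mathbb P_x$ simultaneously, in such a way that

$$\Phi^r_t\circ\theta_\sigma=\Phi^r_{\sigma+t}(\Phi^r_\sigma)^{-1}\tag{4.4}$$

almost surely at each finite stopping time $\sigma$; see [5, Section 3].

Let $\Xi$ be the event that $\Phi^r$ converges locally uniformly on $[0,\zeta[$, and put $g(x)=\mathbb P_x(\Xi^c)$. The function $g$ is Borel, because Lemma 2.1 expresses each $\Phi^r$ as a limit in $\mathbb P_x$-probability of Borel functionals of the path. By (4.4) and the continuity of the group operations, $\Xi\cap\{\sigma<\zeta\}\subset\theta_\sigma^{-1}\Xi$ almost surely.

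Suppose that $\{g>0\}$ is not exceptional. Then it contains a compact set whose hitting time $\sigma$ satisfies $\mathbb P_m(\sigma<\infty)>0$. The strong Markov property gives

$$0<\mathbb E_m[g(X_\sigma);\sigma<\infty]\le\mathbb P_m(\Xi^c)=0,$$

a contradiction. Hence $g=0$ q.e. Interlacing two sequences shows that their limits agree. The multiplicative property follows from (4.4). ∎

Next we verify that the flow satisfies the equation. We write $V(y)\,z$ for $(z\cdot V)(y)$.

**Theorem 4.2** (The integral equation). *In the setting of Theorem 4.1, fix $y$ and put $Y_t=\Phi_t(y)$. As $h\to0$, the trapezoidal sums*

$$\sum_{jh\le t}\frac{V(Y_{(j-1)h})+V(Y_{jh})}2\,(A_{jh}-A_{(j-1)h})$$

*converge u.c.p. to an rcll process $\int_0^tV(Y_s)\circ dA_s$. Moreover, $\mathbb P_m$-a.e., for all $t<\zeta$ we have $Y_t=\exp(\Delta A_t\cdot V)(Y_{t-})$ and*

$$Y_t=y+\int_0^tV_0(Y_s)\,ds+\int_0^tV(Y_s)\circ dA_s+\sum_{s\le t}\Big\{\Delta Y_s-\frac{V(Y_s)+V(Y_{s-})}2\,\Delta A_s\Big\}.\tag{4.5}$$

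*The last sum converges absolutely.*

*Proof.* By localization, assume that $u\in\mathcal F^k$. For a classical pair, the trapezoidal sums converge to $\int V(Y_-)\,dA+\frac12[V(Y),A]$ by [27, Chapter II]. In that case (4.5) is a rewriting of (2.5).

Take classical pairs converging to $(V,u)$, and mark their objects by $r$. By Theorem 4.1(3), $Y^r\to Y$ u.c.p. By (2.2), the jumps of $A^r$ converge to those of $A$ in $\ell^2$, in measure. This gives the formula for the jumps of $Y$.

Each summand in (4.5) is a continuous function of $(V,Y_{s-},\Delta A_s)$. It is at most $C|\Delta A_s|^2$ when the arguments are bounded. So the jump sums converge as $r\to\infty$, as do the drift integrals. It remains to prove that the trapezoidal sums for $(V^r,u^r)$ approach those for $(V,u)$, uniformly in $h$.

Put $b_u(x)=\int(u(x')-u(x))P_h(x,dx')$, with $b_u=0$ at the cemetery, and

$$d_j^u=(A_{jh}-A_{(j-1)h})\mathbf 1_{\{jh<\zeta\}}-b_u(X_{(j-1)h}),\qquad\hat d_j^u=A_{(j-1)h}-A_{jh}-b_u(X_{jh}).$$

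With $H_j=V\circ\Phi_{jh}$, on $\{Nh<\zeta\}$ twice the trapezoidal sum up to time $jh$ equals

$$\sum_{i\le j}H_{i-1}(y)\,d_i^u-\sum_{i\le j}H_i(y)\,\hat d_i^u+H_0(y)\,b_u(X_0)-H_j(y)\,b_u(X_{jh}).\tag{4.6}$$

By (2.1), $\mathbb E_m\max_{j\le N}|b_u(X_{jh})|^2\le2(T+1)\mathcal E(u)$. Since $b_u$ is linear in $u$, the last two terms of (4.6) have the required stability.

For the first two terms we use the following estimate. If $H_j$ is any adapted field with $\|H_j\|_{C^{1/2}(D_R)}\le a$, then

$$\mathbb E_m\max_{j\le N}\Big\|\sum_{i\le j}H_{i-1}d_i^u\Big\|^2_{C^{1/8}(D_R)}\le Ca^2T\,\mathcal E(u).\tag{4.7}$$

Indeed, $C^{1/2}\subset W^{1/4,p}\subset C^{1/8}$ on $D_R$ for $p=16n$. The middle space is a subspace of an $L^p$ space. Its martingales therefore satisfy $\mathbb E\max_j\|M_j\|^2\le C\sum_j\mathbb E\|M_j-M_{j-1}\|^2$; see [26]. Together with (2.1), this proves (4.7). By truncating $H_j$, the estimate remains valid on the event where the bound $a$ holds.

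The fields $H_j^r$ are bounded in $C^{3/4}(D_R)$ and converge uniformly to $H_j$, in measure and uniformly in $j$ and $h$. Hence they converge in $C^{1/2}(D_R)$. Applying (4.7) to $(H^r-H,u)$ and to $(H^r,u^r-u)$ settles the first term of (4.6).

For the second term, write

$$H_j(y)=\hat H_j(\Phi_{Nh}(y)),\qquad\hat H_j=V\circ\big(\Phi_{jh}\Phi_{Nh}^{-1}\big).$$

By Theorem 4.1(4), $\hat H_j$ depends only on the path in $[jh,Nh]$. Time reversal shows that (4.7) holds on $\{Nh<\zeta\}$ for the fields $\sum_{i>j}\hat H_i\hat d_i^u$. As before, these fields are approximated in $C^{1/8}(D_R)$ by their counterparts with index $r$. Their Hölder norms are bounded in measure. We may thus evaluate them at the random points $\Phi_{Nh}(y)$ and $\Phi^r_{Nh}(y)$, which are bounded and whose distance tends to zero in measure. This settles the second term. ∎

**Remark 4.1.** (1) If $A$ is continuous and $V_0=0$, Theorem 4.1(1) is the usual Wong–Zakai theorem for polygonal approximations on equally spaced grids. The Lipschitz condition cannot be replaced by a Hölder condition of order less than one, since the approximating ordinary differential equations may then have several solutions.

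(2) The jump correction in (4.5) has the same form as the one in the Fisk–Stratonovich Itô formula of [16, Theorem 4.3]. The integrability condition on large jumps that is needed there for Fukushima's decomposition is not needed here.

(3) For merely Lipschitz fields, the solution is unique in the sense of Theorem 4.1(1) and (3): all these approximations have the same limit. We do not prove that (4.5) has no other solution. The next section gives uniqueness of that kind for $C^{1,\varepsilon}$ fields.

## 5. Uniqueness and Sobolev vector fields

Let $C_b^{1,\varepsilon}$ denote the bounded fields with bounded, $\varepsilon$-Hölder derivative, where $0<\varepsilon<1$.

Let $(A,\mathbb A)$ be a continuous geometric $p$-rough path, $2<p<3$, and let $V_0=0$. Following Davie [7], we call a continuous path $Y$ a *solution of the rough equation* if, on each compact interval,

$$\Big|Y_t-Y_s-\sum_iV_i(Y_s)(A^i_t-A^i_s)-\sum_{i,j}(\partial_{V_i}V_j)(Y_s)\,\mathbb A^{ij}_{s,t}\Big|\le\omega(s,t)^\gamma\tag{5.1}$$

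for some $\gamma>1$ and some continuous superadditive function $\omega$ vanishing on the diagonal. No adaptedness is required.

**Theorem 5.1.** *Let $u\in(\dot{\mathcal F}_{\rm loc})^k$. Suppose that $A$ is continuous, and that the canonical lifts of its dyadic polygonal interpolations converge to $(A,\mathbb A)$ in $p$-variation, in measure, on compact subintervals of $[0,\zeta[$. Let $V_0=0$ and $V_i\in C_b^{1,\varepsilon}$ with $\varepsilon>p-2$. Then, $\mathbb P_m$-a.e., for all $y$ simultaneously, $\Phi_t(y)$ is the unique solution of the rough equation starting from $y$.*

*Proof.* For smooth fields, Lyons' continuity theorem [20] identifies the rough flow with the limit of the polygonal approximations, that is, with $\Phi$. This flow satisfies (5.1) with $\gamma=(2+\varepsilon)/p$ and a function $\omega$ depending only on the rough path and a bound for the $C_b^{1,\varepsilon}$ norms [13, Corollary 10.15]. Mollify $V$ and use Theorem 4.1(3). We find that $\Phi_t(y)$ satisfies (5.1) for all $y$, with a common $\omega$.

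Let $Y$ be any solution on $[0,T]$, and put $f(t)=\Phi_t^{-1}(Y_t)$. The solutions $Y$ and $\Phi_\cdot(f(s))$ agree at time $s$. So, after enlarging $\omega$ and decreasing $\gamma$, (5.1) gives $|Y_t-\Phi_t(f(s))|\le2\omega(s,t)^\gamma$. The maps $\Phi_t^{-1}$, $t\le T$, are uniformly $\alpha$-Hölder on compact sets for every $\alpha<1$. Hence

$$|f(t)-f(s)|\le C\,|Y_t-\Phi_t(f(s))|^\alpha\le C\,\omega(s,t)^{\alpha\gamma}.$$

Choosing $\alpha\gamma>1$ shows that $f$ is constant. ∎

Now let $X$ be Brownian motion on $\mathbb R^k$ and $u(x)=x$. Then $\Phi$ is a functional of the increments of $X$. It can therefore be evaluated on any Brownian motion $B$, on any filtered probability space.

**Theorem 5.2.** *Let $V_0$ be bounded and Lipschitz, and let $V_1,\dots,V_k\in C_b^{1,\varepsilon}$. For every $y\in\mathbb R^n$, the Itô equation*

$$dY_t=\sum_{i=1}^kV_i(Y_t)\,dB^i_t+\Big(V_0+\frac12\sum_{i=1}^k\partial_{V_i}V_i\Big)(Y_t)\,dt,\qquad Y_0=y,\tag{5.2}$$

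*has a pathwise unique solution, namely $Y_t=\Phi_t(y)$.*

*Proof.* For mollified fields, $\Phi_t(y)$ solves the corresponding equation, by Lemma 2.1. The coefficients of (5.2) are uniform limits of the coefficients of these equations. So Theorem 4.1(3) shows that $\Phi_t(y)$ solves (5.2).

Let $Y$ be any solution. Fix $T$, and put $h=T/N$ and $t_j=jh$. On $[t_{j-1},t_j]$, set $Y'_t=\Phi_t\Phi_{t_{j-1}}^{-1}(Y_{t_{j-1}})$. The map $\Phi_t\Phi_{t_{j-1}}^{-1}$ is independent of the past up to $t_{j-1}$. Hence $Y'$ solves (5.2) on this interval, with the same initial value as $Y$.

Put $D=Y-Y'$. The coefficients are bounded, so $\mathbb E|D_t|^2\le Ch$. The diffusion coefficients are Lipschitz and the drift is $\varepsilon$-Hölder. Therefore

$$\mathbb E|D_t|^2\le C\int_{t_{j-1}}^t\mathbb E|D_s|^2\,ds+Ch\int_{t_{j-1}}^t\mathbb E|D_s|^{2\varepsilon}\,ds\le C\int_{t_{j-1}}^t\mathbb E|D_s|^2\,ds+Ch^{2+\varepsilon}.$$

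By Gronwall's lemma, $\mathbb E|D_{t_j}|^2\le Ch^{2+\varepsilon}$.

As in the preceding proof,

$$|\Phi_T^{-1}(Y_T)-y|\le C'\sum_{j=1}^N|D_{t_j}|^\alpha,$$

with an a.s. finite $C'$ independent of $N$. The expectation of the sum is at most $CN^{1-\alpha(1+\varepsilon/2)}$, which tends to zero for $\alpha$ close to $1$. Hence $Y_T=\Phi_T(y)$. ∎

By stopping, pathwise uniqueness extends to locally $C^{1,\varepsilon}$ fields and a locally Lipschitz drift, up to explosion.

Our last result goes below the Lipschitz class. A divergence-free field $W\in H^1(\mathbb T^n)$ has a unique measure-preserving flow, defined almost everywhere. This flow is stable in measure under $L^2$ convergence of the fields [9]. We use it to define $\exp(W)$ in (2.4).

**Theorem 5.3.** *Let $u\in(\dot{\mathcal F}_{\rm loc})^k$ and $V_0=0$. Let $V_1,\dots,V_k\in H^1(\mathbb T^n;\mathbb R^n)$ be divergence-free. Then $\Phi^h(y)$ converges u.c.p., with respect to $\mathbb P_m\otimes dy$, to an rcll process $\Phi_t(y)$. The maps $\Phi_t$ preserve Lebesgue measure. In the same sense, $\Phi$ depends continuously on $V\in L^2$ within bounded sets of $H^1$.*

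*Proof.* We may assume that $u\in\mathcal F^k$. Consider two pairs $(V,u)$ and $(\tilde V,\tilde u)$, whose $H^1$ norms and energies are at most $\Lambda$. Suppose that

$$\|V-\tilde V\|_{L^2}+\mathcal E(u-\tilde u)^{1/2}\le\delta,\qquad0<\delta\le1.$$

We claim that for each $\varepsilon>0$ there is $a=a(\varepsilon,\Lambda,K,T)$ such that, for all $h\le1$,

$$(\mathbb P_m\otimes dy)\Big(\Omega_{K,T}\cap\Big\{\max_{jh\le T}\operatorname{dist}\big(\Phi^h_{jh}(y),\tilde\Phi^h_{jh}(y)\big)>a\delta\Big\}\Big)\le\varepsilon.\tag{5.3}$$

By stability for fixed $h$, it suffices to prove this for smooth fields.

Take $W=\mathbb T^n\times\mathbb T^n$, and put

$$\kappa(y,y')=\delta+\operatorname{dist}(y,y'),\qquad\mu=c_\delta\,\kappa^{-n-1}\,dy\,dy'.$$

The probability $\mu$ has uniform marginals, and $\mu(\kappa>a\delta)\le C/a$. Use the kernel in (4.1), with $z=(z',z'')$ the increment of $(u,\delta^{-1}(\tilde u-u))$. Set

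$$F_z(y,y')=\big(\exp(z'\cdot V)y,\ \exp((z'+\delta z'')\cdot\tilde V)y'\big),\qquad\xi(z,w)=\log\frac{\kappa(F_zw)}{\kappa(w)}.$$

The function $\xi$ is odd. Since $F_z$ preserves Lebesgue measure, $J=\exp\big(-(n+1)\sum_j\xi_j\big)$.

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. The standard inequality

$$|V(y)-V(y')|\le C\operatorname{dist}(y,y')\big(\mathcal M|\nabla V|(y)+\mathcal M|\nabla V|(y')\big)$$

gives, with $(y_\theta,y'_\theta)=F_{\theta z}w$,

$$|\xi(z,w)|\le|z|\int_0^1\big(g(y_\theta)+g(y_\theta')\big)\,d\theta,\qquad g=C\mathcal M|\nabla V|+\delta^{-1}|V-\tilde V|+|\tilde V|.$$

Here $\|g\|_{L^2}\le C(\Lambda)$. For a fixed path of the chain, the law of $w_j$ under $\mu$ has uniform marginals. It follows that

$$\int Q\,d\mu\le C\Big(\sum_j|z_j|^2+\sum_jq(x_j)\Big).$$

The $\mathbf P$-integral of the right-hand side is bounded uniformly in $h$ and $\delta$.

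Lemma 3.1 with $\lambda=(n+3)/2$ now shows that $S^*$ is uniformly bounded in $\mathbb P_m\otimes\mu$-measure on $\Omega_{K,T}$. Consequently

$$\max_j\operatorname{dist}\big(\Phi^h_{jh}(y),\tilde\Phi^h_{jh}(y')\big)\le\kappa(y,y')\,e^{S^*}\le a\delta/2$$

outside a set of measure $\varepsilon/2$, for large $a$. The same holds for $\tilde\Phi^h(y)$ and $\tilde\Phi^h(y')$, by taking both pairs equal to $(\tilde V,\tilde u)$. The triangle inequality proves (5.3).

Lemma 2.1 applies to smooth periodic fields, and their classical flows preserve Lebesgue measure. We conclude as in Step 2 of the proof of Theorem 4.1, using (5.3) in place of Lemma 4.2. ∎

**Example 5.1** (Divergence form operators). Let $\mathcal E(f,f)=\frac12\int_{\mathbb R^k}a\nabla f\cdot\nabla f\,dx$, where $a$ is symmetric, bounded, measurable and uniformly elliptic. Take $u(x)=x$. Theorem 4.1 solves (1.1), driven by the diffusion itself, for Lipschitz fields. The hypothesis of Theorem 5.1 holds for every $p\in\,]2,3[$ by [12, 19]. So the rough equation almost surely has a unique solution from every initial point, for fixed fields in $C_b^{1,\varepsilon}$ with any $\varepsilon>0$. This is one derivative less than the deterministic theory requires.

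**Example 5.2** (Symmetric jump processes). Let

$$\mathcal E(f,f)=\iint(f(x)-f(x'))^2\,\mathbf J(dx\,dx')$$

be a regular Dirichlet form on $L^2(\mathbb R^k)$ whose domain contains $C_0^\infty(\mathbb R^k)$. The coordinate functions belong to $\dot{\mathcal F}_{\rm loc}$. Theorems 4.1 and 4.2 give a flow of homeomorphisms solving the canonical equation driven by $X$, for all Lipschitz fields. No regularity of $\mathbf J$ and no moment of the large jumps is needed, and $X$ need not be a semimartingale.
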